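# Uniqueness with arbitrary measure data for doubly nonlinear diffusion and for the p-Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that nonnegative finite-mass solutions of $\partial_tu=\Delta_pu^m$ are determined by their initial trace, which may be any finite measure. This holds for all $p>1$ and $m>0$ for which the Barenblatt solution exists. The underlying theorem is local, and it covers asymptotically homogeneous nonlinearities and no-flux boundaries. It makes the associated Wasserstein gradient flow on a bounded domain a continuous semigroup on all probability measures. It also answers the uniqueness question left open by DiBenedetto and Herrero in 1989. By the same method we prove that $-\Delta_pu=\mu$ has only one renormalized solution for every finite signed measure $\mu$.

## 1. Introduction

Let $1<p<\infty$, $p'=p/(p-1)$, $A(\xi)=|\xi|^{p-2}\xi$ and $\Delta_pw=\operatorname{div}A(\nabla w)$. The equation
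$$\partial_tu=\Delta_ph(u)\tag{1}$$
is the gradient flow of $\int f(u)$ in the Wasserstein space $\mathbb W_{p'}$, where $h'(z)=z^{p'-1}f''(z)$. Caillet and Santambrogio [CS], extending [Ag], construct solutions for general $h$ from suitably integrable data. (Our $p$ is their $q$.) They do not prove uniqueness. The state space consists of all probability measures, and the basic question is whether each of its points determines exactly one trajectory.

### Previous results

For $L^1$ data, well-posedness goes back to Alt–Luckhaus [AL] and Otto [Ot]. For measures and $p=2$, uniqueness is Pierre's theorem [Pi]; geodesically convex energies also give contraction in $\mathbb W_2$ [AGS]. Both arguments depend on $p=2$.

For $p\ne2$, solutions with measure data were constructed in [DH1, DH2, Is]. DiBenedetto and Herrero [DH1] proved uniqueness for data attained in $L^1_{\rm loc}$ and left the case of measures open. For $h(z)=z$, a single Dirac mass was treated in [KV, La]. The abstract of [LJ] announces uniqueness "with respect to the initial trace" for $h(z)=z$ and $p>2$, with absorption; I have not been able to check in which topology the trace is taken there.

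For the stationary problem $-\Delta_pu=\mu$ with $p\le d$, uniqueness is known for $L^1$ data [B+] and for measures that vanish on sets of zero capacity [BGO]. It is also known for a Dirac mass [KiV], for $p=2$, and for $p=d$ in suitable domains [GIS, DHM]. Dal Maso, Murat, Orsina and Prignet [DMOP] constructed renormalized solutions for all finite measures. They proved uniqueness only under extra conditions, such as boundedness of the difference of two solutions; see also [Gu]. To my knowledge the general case has remained open.

### Results

We make the following assumption.

**(H)** The function $h:[0,\infty)\to[0,\infty)$ is continuous and strictly increasing, $h(0)=0$, and $h$ is $C^1$ for large $z$. Moreover
$$\lim_{z\to\infty}\frac{zh'(z)}{h(z)}=m\in(0,\infty),\qquad \gamma:=m(p-1)-1>-\frac pd .$$

For $h(z)=z^m$, this is exactly the range in which the Barenblatt source solution exists.

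Let $\Omega\subset\mathbb R^d$ be open with locally Lipschitz, possibly empty, boundary. Let $O\subset\mathbb R^d$ be open and $X=\overline\Omega\cap O$. Gradients are taken in $\Omega$, and all functions and fluxes are then extended by zero. The subscript "loc" refers to compact subsets of $O$ or of $O\times(0,T)$.

A *solution* on $X\times(0,T)$ is a function $u\ge0$ with $u\in L^\infty_{\rm loc}$, $\nabla h(u)\in L^p_{\rm loc}$ and
$$\partial_tu=\operatorname{div}a_u\quad\text{in }\mathcal D'(O\times(0,T)),\qquad a_u:=A(\nabla h(u)).$$
This includes the no-flux condition on $\partial\Omega\cap O$. Taking $\Omega=\mathbb R^d$ gives local solutions in $O$, with no boundary condition. Solutions are continuous in time with values in $L^1_{\rm loc}$ (Section 2). A Radon measure $\mu$ is the *trace* of $u$ if $u(t)\to\mu$ against $C_c(O)$ as $t\downarrow0$.

**Theorem 1.** *Assume (H). If solutions $u,v$ have traces $\mu,\nu$, then $(u-v)_+$ has trace $(\mu-\nu)_+$. In particular, if $\mu=\nu$, then $u(t)-v(t)\to0$ in $L^1_{\rm loc}$.*

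**Theorem 2.** *Assume (H). Let $\Omega$ be a bounded Lipschitz domain, or let $\Omega=\mathbb R^d$ and $h(z)=z^m$. Every finite measure $\mu\ge0$ on $\overline\Omega$ is the trace of exactly one solution $S_t\mu$ on $\overline\Omega\times(0,\infty)$ with bounded mass. Mass is conserved, and*
$$\int(S_t\mu-S_t\nu)_+\le(\mu-\nu)_+(\overline\Omega).$$
*If $\mu_n\to\mu$ narrowly, then $S_t\mu_n\to S_t\mu$ in $L^1$, locally uniformly in $t>0$. For bounded $\Omega$, $S$ is a jointly continuous semigroup on all of $\mathbb W_{p'}(\overline\Omega)$.*

**Theorem 3.** *Let $p>2d/(d+1)$. Two nonnegative solutions of $\partial_tu=\Delta_pu$ on $\mathbb R^d\times(0,T)$ with the same trace coincide. No growth condition is needed.*

**Theorem 4.** *Let $\Omega$ be any bounded open set, $1<p\le d$, and $\mu$ any finite signed measure on $\Omega$. The problem $-\Delta_pu=\mu$, $u|_{\partial\Omega}=0$, has exactly one renormalized solution.*

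The existence part of Theorem 4 is in [DMOP].

### The method

Kato's inequality for two solutions has a defect measure, which records where their graphs cross. This measure is finite up to $t=0$, so it disappears when we blow up at a typical point of the initial measure.

For $h(z)=z^m$, we apply this to all the rescaled solutions
$$u_\lambda(x,t)=\lambda u(x,\lambda^\gamma t),\qquad v_\lambda(x,t)=\lambda v(x,\lambda^\gamma t),\qquad\lambda>0 .$$
In the limit, any two of their graphs are tangent wherever they meet. A rigidity theorem then shows that the blow-ups of $u$ and $v$ are ordered.

The family $u_\lambda$ comes from Bénilan–Crandall [BC]; its elliptic counterpart is related to the Díaz–Saá inequality [DS]. Removing a defect measure by blow-up is an idea from Vasseur's trace theorem for conservation laws [Va]. Sections 2 and 3 use standard techniques. Section 6 proves Theorem 4 and can be read independently.

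## 2. Kato's inequality and compactness

We use the standard chain rule [AL, Ot]. Suppose that $u$ is locally bounded, $\nabla h(u)\in L^p_{\rm loc}$, and $\partial_tu=\operatorname{div}b+f$ with $b\in L^{p'}_{\rm loc}$ and $f\in L^1_{\rm loc}$. Let $g$ be Lipschitz and nondecreasing. Let $\zeta(x)$ be locally bounded with $\nabla\zeta\in L^p_{\rm loc}$, and let $\partial_zG(x,z)=g(h(z)-\zeta(x))$. With $\mathsf g=g(h(u)-\zeta)$, every test function $\phi$ satisfies
$$\iint\big[-G(x,u)\partial_t\phi+b\cdot\nabla(\mathsf g\phi)-f\mathsf g\phi\big]=0.\tag{2}$$
(One tests with forward and backward time averages of $\mathsf g\phi$ and uses the convexity of $G$.)

Now let $u$ be a solution, $\zeta=0$ and $G\ge0$. Let $0\le\phi\le1$ vanish on the parabolic boundary of a cylinder. Young's inequality gives
$$\sup_t\int G(u)\phi^p+\iint g'|\nabla h(u)|^p\phi^p\le C\iint\Big[G(u)|\partial_t\phi|+\frac{|g|^p}{(g')^{p-1}}|\nabla\phi|^p\Big].\tag{3}$$
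Here $g$ and $g'$ are evaluated at $h(u)$, and the quotient is $0$ where $g=0$.

Put $w_s(t)=h(u(t+s))-h(u(t))$. Integrating the equation over $(t,t+s)$ gives
$$\frac1s\iint(u(t+s)-u(t))\,w_s\phi=-\iint\Big(\frac1s\int_t^{t+s}a_u\Big)\cdot\nabla(w_s\phi).\tag{4}$$

**Lemma 5** (Kato's inequality, after [Ot]). *For solutions $u,v$, put $J[u,v]=1_{\{u>v\}}(a_u-a_v)$. Then*
$$\mathscr D[u,v]:=\operatorname{div}J[u,v]-\partial_t(u-v)_+$$
*is a nonnegative measure. This remains true if $\partial_tu=\operatorname{div}a_u+f$ with $0\ge f\in L^1_{\rm loc}$.*

*Proof.* Let $g_\delta(w)=\min(w_+/\delta,1)$ and $\phi(x,t,s)\ge0$. Apply (2) to $u(x,t)$ with $g=g_\delta$ and $\zeta=h(v(x,s))$. Apply it to $v(x,s)$ with $g(w)=-g_\delta(-w)$ and $\zeta=h(u(x,t))$. In both cases normalize $G$ to vanish where $h(z)=\zeta$.

Integrate in the remaining time variable and add. The terms containing $g_\delta'$ have a nonnegative sum, since $A$ is monotone. Dropping them and letting $\delta\to0$ gives
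$$\iiint\big[(u-v)_+(\partial_t+\partial_s)\phi-1_{\{u>v\}}(a_u-a_v)\cdot\nabla\phi\big]\ge0 .$$
Now let $\phi$ concentrate on $s=t$. The flux term converges because $a_u=a_v$ a.e. on $\{u=v\}$. ∎

Since $\max(u,v)=v+(u-v)_+$, **if $\mathscr D[u,v]=0$ then $\max(u,v)$ is a solution.**

Lemma 5 also gives, for a compact cylinder $K\times I$ and a slightly larger one $K'\times I'$,
$$\operatorname*{ess\,sup}_{t\in I}\int_K|u-v|\le C\iint_{K'\times I'}\big(|u-v|+|a_u-a_v|\big).\tag{5}$$
Taking for $v$ a time translate of $u$ shows that $u\in C((0,T);L^1_{\rm loc})$.

A *model domain* is $\mathbb R^d$ or the epigraph of a Lipschitz function. Constants below may depend on a bound for its Lipschitz constant.

**Lemma 6.** *Let $u_n$ be locally uniformly bounded solutions for nonlinearities $h_n\to h$ locally uniformly. Suppose the domain is fixed, or the domains are model domains whose defining functions converge locally uniformly. Along a subsequence, $u_n\to u$ and $a_{u_n}\to a_u$ in $L^1_{\rm loc}$, where $u$ is a solution for $h$. For two such sequences, $J[u_n,v_n]\to J[u,v]$ in $L^1_{\rm loc}$.*

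*Proof.* By (3) with $g(w)=w$, the gradients $\nabla h_n(u_n)$ are bounded in $L^p_{\rm loc}$. So the fluxes are equi-integrable, and it suffices to prove convergence away from the boundary.

The right side of (4) is bounded. Since $h$ is strictly increasing, the time increments of $h_n(u_n)$ are uniformly small in measure. The gradient bound controls the space increments. Thus, along a subsequence, $u_n\to u$ a.e. and $a_{u_n}\rightharpoonup b$ in $L^{p'}_{\rm loc}$, with $\partial_tu=\operatorname{div}b$.

Apply (2) with $g(w)=w$ to $u_n$ and to $u$. This gives $\iint a_{u_n}\cdot\nabla h_n(u_n)\,\phi\to\iint b\cdot\nabla h(u)\,\phi$, and hence
$$\iint(a_{u_n}-a_u)\cdot(\nabla h_n(u_n)-\nabla h(u))\,\phi\to0 .$$
By strict monotonicity the gradients converge in measure. The last assertion follows because $a_u=a_v$ a.e. on $\{u=v\}$. ∎

## 3. Estimates near the initial time

Put
$$h_k(z)=h(kz)/h(k),\qquad\tau(r,k)=r^pk\,h(k)^{1-p}.$$
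If $u$ solves (1), then $k^{-1}u(rx,\tau(r,k)t)$ solves (1) with $h_k$ in place of $h$. Also $h_k(z)\to z^m$ locally uniformly as $k\to\infty$.

Fix a small $\varepsilon=\varepsilon(d,p,m)>0$ and define $\alpha>0$ by
$$1/\alpha=p/d+\gamma-\varepsilon(p-1).$$
Then $\alpha\gamma<1$. By (H), there is $k_0$ such that for all $k\ge k_0$
$$z^{m-\varepsilon}\le h_k(z)\le z^{m+\varepsilon}\quad(z\ge1),\qquad h_k'\ge c>0\ \text{ on }[\tfrac12,1].$$
In the next two lemmas the domain is a model domain and the nonlinearity is $h_k$ with $k\ge k_0$. All sets are intersected with the domain, and the constants do not depend on $k$.

**Lemma 7.** *Let $u$ be a solution in $Q=B_1\times(-1,0)$, and let $Q'=B_{1/2}\times(-\frac12,0)$. There is $\varepsilon_0>0$ such that:*

*(a) if $u\le2$ and $|\{u>\frac12\}\cap Q|\le\varepsilon_0$, then $u\le1$ in $Q'$;*

*(b) if $|\{u<1\}\cap Q|\le\varepsilon_0$, then $u\ge\frac12$ in $Q'$.*

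*Proof.* In (a) take $\ell_j=1-2^{-j-1}$ and the upper signs below. In (b) take $\ell_j=\frac12+2^{-j-1}$ and the lower signs. Let cylinders $Q_j$ shrink dyadically from $Q$ to $Q'$, and let $\phi_j$ be a cutoff for $Q_j$ equal to $1$ on $Q_{j+1}$. Put
$$Y_j=|\{\pm(u-\ell_j)>0\}\cap Q_j|,\qquad f=\phi_j^p\min\{(u-\ell_j)_\pm,2^{-j-2}\}.$$
Inequality (3) with $g(w)=\pm(w-h_k(\ell_j))_\pm$, followed by Hölder's inequality, gives $\sup_t\int f^2+\iint|\nabla f|\le C^{j+1}Y_j$. By the $W^{1,1}$ Sobolev inequality,
$$\iint f^{1+2/d}\le C\Big(\sup_t\int f^2\Big)^{1/d}\iint|\nabla f| .$$
Hence $Y_{j+1}\le C^{j+1}Y_j^{1+1/d}$, and $Y_j\to0$ if $Y_0$ is small. ∎

**Lemma 8.** *Let $u$ be a solution in $B_5\times(0,T')$, with $T'\le1$ and $\int_{B_5}u(t)\le M$. There are $\delta=\delta(d,p,m)>0$ and $C=C(M)$ such that, for $t<T'$,*
$$u(t)\le Ct^{-\alpha}\ \text{ in }B_3,\qquad\int_0^t\!\!\int_{B_2}|a_u|\le Ct^\delta .$$

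*Proof.* For $\ell\ge1$ put $r_\ell=(2M/(\varepsilon_0\ell))^{1/d}$ and $\tau_\ell=r_\ell^p\,\ell\,h_k(\ell)^{1-p}\le C\ell^{-1/\alpha}$. Rescale Lemma 7(a) and use the mass bound. This shows that if $u\le2\ell$ on $B_\rho\times(t_1,t_2)$, then $u\le\ell$ on $B_{\rho-r_\ell}\times(t_1+\tau_\ell,t_2)$.

For $t_2<T'$, the function $u$ is bounded on $B_4\times(t/2,t_2)$. Descend through the levels $2^j\ell$. We get $u\le\ell$ on $B_3\times(t,t_2)$ provided $\sum_jr_{2^j\ell}\le1$ and $\sum_j\tau_{2^j\ell}\le t/2$. Both conditions hold for $\ell=Ct^{-\alpha}$.

Let $H=1+h_k(u)$. On $B_3\times(t/4,t)$ we now have
$$H^\varepsilon\le Ct^{-\varepsilon'},\qquad H^{p-1}\le C(1+u)t^{-\beta},$$
where $\varepsilon'=\varepsilon\alpha(m+\varepsilon)$ and $\beta=\alpha(\gamma+\varepsilon(p-1))_+$. As $\varepsilon\to0$, $\varepsilon'\to0$ and $\beta$ tends to a limit less than $1$.

Inequality (3) with $g(w)=(1+w)^\varepsilon$ gives $\int_{t/2}^t\int_{B_2}H^{\varepsilon-1}|\nabla H|^p\le Ct^{-\varepsilon'}$. By Hölder's inequality,
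$$\int_{t/2}^t\!\int_{B_2}|\nabla H|^{p-1}\le Ct^{-\varepsilon'/p'}\Big(\int_{t/2}^t\!\int_{B_2}H^{p-1}\Big)^{1/p}\le Ct^{(1-\beta)/p-\varepsilon'/p'} .$$
The exponent is positive for small $\varepsilon$. Sum over dyadic time intervals. ∎

**Lemma 9.** *Let $u$ be a solution on $X\times(0,T)$ with trace $\mu$, and let $0\in X$. There are $R_0,k_1,c,C>0$ with the following property. Suppose $k\ge k_1$ and $\mu(B_R)\le kR^d$ for $r\le R\le5R_0$. Then for $r\le R\le R_0$, $\tau=\tau(R,k)$ and $t<\min(T/2,c\tau)$,*
$$\int_{B_R}u(t)\le CkR^d,\qquad\sup_{B_R}u(t)\le Ck(t/\tau)^{-\alpha},\qquad\int_0^t\!\!\int_{B_R}|a_u|\le CkR^{d+1}(t/\tau)^\delta .$$

*Proof.* Choose $R_0$ so that $\overline B_{5R_0}\subset O$ and $\Omega$ agrees there with a model domain. We prove the first bound with constant $L=2^d+1$. For $R_0\le R\le5R_0$ it holds if $k_1\ge k_0$ is large enough.

Suppose it holds for $5R$. Apply Lemma 8 to $k^{-1}u(Rx,\tau t)$, with $M=5^dL$. This gives the other two bounds on $B_{2R}$, with constants independent of $c\le1$. Testing the equation with a cutoff gives
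$$\int_{B_R}u(t)\le\mu(B_{2R})+Cc^\delta kR^d\le LkR^d$$
if $c$ is small. Downward induction on $R$ finishes the proof. ∎

In particular, $a_u$ is locally integrable up to $t=0$. Let $u,v$ have traces, and test the definition of $\mathscr D[u,v]$ with functions of $x$. We find that $\mathscr D[u,v]$ is finite on $K\times(0,T/2)$ for compact $K\subset O$, and that $(u-v)_+$ has a trace $\omega$. For $\phi\in C_c^\infty(O\times[0,T))$,
$$\iint\big[(u-v)_+\partial_t\phi-J[u,v]\cdot\nabla\phi\big]+\int\phi(\cdot,0)\,d\omega=\int\phi\,d\mathscr D[u,v].\tag{6}$$
Similarly, (2) with $g(w)=\min(w,\ell)$ shows that the measure
$$\mathscr E_\ell[u]:=1_{\{h(u)<\ell\}}|\nabla h(u)|^p\,dx\,dt$$
is finite on $K\times(0,T/2)$.

**Lemma 10.** *Let $\mathscr E$ be a finite measure on $\mathbb R^d\times(0,T)$ and $\sigma$ a Radon measure on $\mathbb R^d$. For $\sigma$-a.e. $x$,*
$$\mathscr E(B_r(x)\times(0,t))/\sigma(B_r(x))\to0\quad\text{as }(r,t)\to(0,0).$$

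*Proof.* Fix $t=1/j$. By Besicovitch's differentiation theorem, the quotient converges $\sigma$-a.e. as $r\to0$ to some $e_j(x)$, with $\int e_j\,d\sigma\le\mathscr E(\mathbb R^d\times(0,1/j))$. Hence $e_j\downarrow0$ $\sigma$-a.e. The quotient is monotone in $t$, so the claim follows. ∎

## 4. Rigidity

In this section $h(z)=z^m$, the set $D\subset\mathbb R^d$ is open and connected, and $U$ is a local solution in $D\times(0,\infty)$. Let $P$ be the open set of points near which $U$ is essentially bounded below by a positive constant. We will not need continuity of $U$ on $\partial P$.

**Lemma 11.** *(a) For every $t_0>0$, we have $(x,t_0)\in P$ for a.e. $x$ with $U(x,t_0)>0$.*

*(b) Let $(x_0,t_0)\in P$. If $\gamma\le0$, then $D\times\{t_0\}\subset P$. If $\gamma>0$, then $\{x_0\}\times[t_0,\infty)\subset P$, and $P$ meets $\{x_1\}\times(0,\infty)$ for every $x_1\in D$.*

*Proof.* (a) Put $k=U(x,t_0)/2$ and $u_r(y,s)=k^{-1}U(x+ry,t_0+\tau(r,k)s)$. For a.e. such $x$, $u_r(\cdot,0)\to2$ in $L^1_{\rm loc}$ as $r\to0$. Apply Lemma 10 to $|\nabla U^m|^p\,dx\,dt$ on both sides of $t_0$, with $\sigma$ equal to Lebesgue measure. It shows that also $\nabla u_r^m\to0$ in $L^p_{\rm loc}$ for a.e. such $x$.

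By Lemma 6 and (5), $u_r\to2$ in $L^1_{\rm loc}(\mathbb R^{d+1})$. Now apply Lemma 7(b) on $B_1\times(-\frac34,\frac14)$.

(b) By connectedness, it suffices to move along a segment $[x_0,x_1]\subset D$. Choose $N>1/m$ with $N\gamma<p-1$; this is possible because $\gamma/m<p-1$. Then $\beta=(Nm-1)(p-1)$ lies in $(0,N)$. For small $\rho$, put $q(y)=(\rho^{p'}-|y|^{p'})_+$ and $\Phi=q^N$. We have $A(\nabla\Phi^m)=-cq^\beta y$ with $c>0$, so
$$\Delta_p\Phi^m=c\,\big(\beta p'|y|^{p'}q^{\beta-1}-d\,q^\beta\big)1_{B_\rho}\in L^1 .$$
For any vector $b$ there is $K>0$ with $\Delta_p\Phi^m+b\cdot\nabla\Phi+K\Phi\ge0$. Indeed, $q^{\beta-1}$ dominates near $\partial B_\rho$, and $K\Phi$ dominates elsewhere. Therefore
$$\underline u=\eta e^{-Ks}\Phi(x-x_0-sb),\qquad\frac{ds}{dt}=(\eta e^{-Ks})^\gamma,$$
is a subsolution. Start it with $s=0$ at any time close to $t_0$. For small $\eta\le1$ it is then initially below $U$. By Lemma 5 it stays below $U$ as long as its support stays in $D$.

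With $b=(x_1-x_0)/s_1$, its centre reaches $x_1$ when $s=s_1$. If $\gamma\le0$, this takes time at most $s_1$. Choosing $s_1$ small, we can then make it arrive exactly at $t_0$. If $\gamma>0$, it arrives in finite time, and the choice $b=0$ gives positivity at $x_0$ for all later times. ∎

**Lemma 12.** *In $P$, the functions $U$ and $\nabla U$ are continuous, and $U$ is smooth where $\nabla U\ne0$. Moreover $\partial_tU\in L^2_{\rm loc}(P)$, and $\partial_tU=0$ a.e. on $P\cap\{\nabla U=0\}$.*

*Proof.* In $P$ we have $\partial_tU=\operatorname{div}(cA(\nabla U))$, where $c=(mU^{m-1})^{p-1}$ is locally bounded above and below. Bounded solutions of such equations are Hölder continuous [Di, Chs. III–IV]. Thus $c$ is Hölder continuous. For such coefficients and every $p>1$, bounded solutions have Hölder continuous gradients [BDGLS, Theorem 1.1]. Where $\nabla U\neq0$ the equation is locally uniformly parabolic, so $U$ is smooth there [LSU].

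For the time derivative, work in a cylinder compactly contained in $P$. Let $w=U^m$. Let $w_\eta$ solve $\partial_tw_\eta=(w-w_\eta)/\eta$, with $w_\eta=w$ at the bottom of the cylinder. Put
$$E=\int_{w_\eta^{1/m}}^U(z^m-w_\eta)\,dz,\qquad 0\le E\le C|w-w_\eta|^2 .$$
Testing with $(w-w_\eta)\phi^2$ and using (2) gives
$$\iint(U-w_\eta^{1/m})\,\partial_tw_\eta\,\phi^2+\iint a_U\cdot\nabla\big((w-w_\eta)\phi^2\big)=\iint E\,\partial_t\phi^2 .$$
Divide by $\eta$. By monotonicity of $A$, $a_U\cdot\partial_t\nabla w_\eta\ge\partial_t|\nabla w_\eta|^p/p$. Hence
$$\iint|\partial_tw_\eta|^2\phi^2\le C+C\iint|\partial_tw_\eta||\phi| ,$$
uniformly in $\eta$. So $\partial_tU\in L^2_{\rm loc}(P)$.

Finally, if $w\in W^{1,p}_{\rm loc}$ and $\Delta_pw\in L^2_{\rm loc}$, then $A(\nabla w)\in W^{1,2}_{\rm loc}$ [CM]. (The theorem is stated for limits of solutions with smooth right-hand sides; mollifying $\Delta_pw$ shows that $w$ is such a limit. For $d=1$ it is trivial.) Apply this at a.e. time. It gives $\operatorname{div}a_U=0$ a.e. on $P\cap\{a_U=0\}$. ∎

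From now on we take $U$ continuous in $P$ and zero outside $P$. By Lemma 11(a), this changes each $U(t)$ only on a null set.

**Proposition 13 (rigidity).** *Let $U,V$ be solutions in $D\times(0,\infty)$ such that:*

1. *$U(t)\not\equiv0$ and $V(t)\not\equiv0$ for all small $t$;*
2. *$U_\lambda(\cdot,1)$ and $V_\lambda(\cdot,1)$ tend to $0$ locally uniformly as $\lambda\to0$;*
3. *the maximum of any two members of $\{U_\lambda,V_\lambda:\lambda>0\}$ is a solution.*

*Then, for some $t_1>0$, either $U\le V$ or $U\ge V$ a.e. on $D\times(0,t_1)$.*

*Proof.* **Step 1: tangency.** Suppose two members $W_1,W_2$ of the family have the same positive value at a point. Lemma 12 applies near this point to $W=\max(W_1,W_2)$. Each $W-W_i$ has a minimum there, so $\nabla W_1=\nabla W=\nabla W_2$ at the point. If this gradient is nonzero, all three functions are smooth nearby. For the same reason, $\partial_tW_1=\partial_tW_2$ at the point.

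If $\gamma\le0$, Lemma 11 shows that $U>0$ on $D\times(0,t_U)$, where $t_U\in(0,\infty]$ is the first time at which $U(t)\equiv0$. The same holds for $V$.

Suppose $\gamma=0$, so that $U_\lambda=\lambda U$. At any point with $t<\min(t_U,t_V)$, choose $\lambda=V/U$. Tangency gives $\nabla(V/U)=0$. So $V=c(t)U$ and $a_V=c(t)a_U$. For $0\le\phi\in C_c^\infty(D)$, $\phi\not\equiv0$, the equation then shows that $\int V\phi\big/\int U\phi$ has zero time derivative. Hence $c$ is constant, and we are done.

**Step 2: a common ODE.** Let $\gamma\ne0$ and put
$$F(x,s)=U_{e^s}(x,1)=e^sU(x,e^{\gamma s}).$$
If $\gamma<0$, reset $F$ to $0$ where $e^{\gamma s}\ge t_U$. Define $\tilde F$ from $V$ in the same way. By Lemma 11, for every $x$ the set $\{s:F(x,s)>0\}$ is an interval $(s_F(x),\infty)$ with $-\infty\le s_F(x)<\infty$. On $\{F>0\}$,
$$\partial_sF=F+\gamma\,\partial_tU_{e^s}(x,1)=F+\gamma\,\Delta_pF^m.\tag{7}$$

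Fix $x$, and let $z>0$ be a value of $y=F(x,\cdot)$ or of $\tilde y=\tilde F(x,\cdot)$. By Step 1, the spatial gradient is the same vector $\xi(x,z)$ wherever either function takes the value $z$. If $\xi(x,z)\ne0$, the $s$-derivative is also the same; call it $\eta(z)$. If $\xi(x,z)=0$, put $\eta(z)=z$.

By Lemma 12 and Fubini's theorem, the following holds for a.e. $x$. The functions $y,\tilde y$ are locally absolutely continuous where they are positive, and there
$$y'=\eta(y),\qquad\tilde y'=\eta(\tilde y)\qquad\text{a.e.}\tag{8}$$

**Step 3: monotonicity.** An absolutely continuous function maps null sets, and its set of critical points, to null sets. So for a.e. value $z$ of $y$, we have $y'(s)=\eta(z)\ne0$ at every $s$ with $y(s)=z$. Two consecutive such points would have derivatives of opposite signs. Thus almost every positive value is taken at most once, and $y$ is monotone on $(s_F(x),\infty)$.

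We claim that $y(s)\to0$ as $s\downarrow s_F(x)$, for a.e. $x$. If $s_F(x)=-\infty$, this is hypothesis 2. If $\gamma<0$ and $t_U<\infty$, it follows from $U(t)\to0$ in $L^1_{\rm loc}$ as $t\uparrow t_U$.

In the remaining case $\gamma>0$, and $U(x,\cdot)$ jumps from $0$ to some $j(x)\ge0$ at $t(x)=e^{\gamma s_F(x)}>0$. Take $\phi\ge0$ in (4). The right side tends to $0$ with the time increment, because $w_s\to0$ and $\nabla w_s\to0$ in $L^p_{\rm loc}$. On the left, the time integral at $x$ has lower limit at least $j(x)^{m+1}\phi(x,t(x))$. By Fatou's lemma, $j=0$ a.e.

So for a.e. $x$, both $y$ and $\tilde y$ are continuous and nondecreasing on $\mathbb R$, with limit $0$ at $-\infty$. In particular $\partial_sF\ge0$ wherever $F$ is smooth.

**Step 4: $\tilde y$ is a translate of $y$.** Fix such an $x$. By symmetry assume $Z:=\sup y\ge\sup\tilde y$. We claim that $\eta>0$ on $(0,Z)$.

Otherwise $\eta(z)=0$ for some $z\in(0,Z)$, and then $\xi(x,z)\ne0$. The set $I=\{y=z\}$ is a compact interval. The function $F$ is smooth near $\{x\}\times I$, and $\partial_sF=0$ on $\{x\}\times I$. Differentiating (7), we see that $\partial_sF\ge0$ solves there a linear uniformly parabolic equation with time variable $\gamma s$. Apply the strong maximum principle at the endpoint of $I$ where $\gamma s$ is smallest. It shows that $y$ stays constant beyond this endpoint, a contradiction.

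By (8) and a change of variables, $\int_{y(s_1)}^{y(s_2)}dz/\eta(z)=s_2-s_1$ on $\{0<y<Z\}$. The same holds for $\tilde y$ on $\{0<\tilde y<Z\}$. Hence there is $\theta(x)$ with $\tilde y(s)=y(s+\theta(x))$ on the latter interval. By continuity and monotonicity, both sides equal $0$ before that interval and $Z$ after it. Thus, for a.e. $x$,
$$\tilde F(x,s)=F(x,s+\theta(x))\quad\text{for all }s.\tag{9}$$

**Step 5: $\theta$ is constant.** Around any point of $D$, choose a ball $B$ and numbers $z_0>0$, $s_2$ such that $F,\tilde F>2z_0$ on $B\times\{s_2\}$. Then choose $s_1<s_2$ such that $F,\tilde F<z_0$ on $B\times\{s_1\}$. Let $\psi$ be smooth, equal to $0$ below $z_0$ and to $1$ above $2z_0$. For a.e. $x\in B$, (9) gives
$$\theta(x)=\int_{\mathbb R}\big[\psi(\tilde F)-\psi(F)\big]ds=\int_{s_1}^{s_2}\big[\psi(\tilde F)-\psi(F)\big]ds .$$
Hence $\theta\in W^{1,p}(B)$, and
$$\nabla\theta(x)=\int_{\mathbb R}\psi'(\tilde F)\,\xi(x,\tilde F)\,ds-\int_{\mathbb R}\psi'(F)\,\xi(x,F)\,ds .$$
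By (9) the two integrals are equal. So $\theta$ is constant on $D$. Since $F$ is nondecreasing in $s$, the functions $F$ and $\tilde F$ are ordered. ∎

## 5. Proofs of Theorems 1–3

**Proof of Theorem 1.** We first prove the theorem for $h(z)=z^m$ and then for general $h$. The two proofs differ only at the end.

The trace $\omega$ of $(u-v)_+$ satisfies $(\mu-\nu)_+\le\omega\le\mu$. Let $f_\mu,f_\nu,f_\omega$ be the densities of $\mu,\nu,\omega$ with respect to $\sigma=\mu+\nu$. We must show that $f_\omega\le(f_\mu-f_\nu)_+$ $\sigma$-a.e. This is clear where $f_\mu f_\nu=0$.

Almost every other point, with respect to $\sigma$, has the three properties below. Fix one and take it as the origin.

- It is a $\sigma$-Lebesgue point of the three densities.
- Lemma 10 holds there for $\mathscr D[u,v]$ and for $\mathscr E_\ell[u]$, $\mathscr E_\ell[v]$ with $\ell\in\mathbb N$. In the power case it also holds for the defect measure of every pair from $\{u_\lambda,v_\lambda:\lambda\in\mathbb Q_{>0}\}$.
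- As $r\to0$, $r^{-d}\sigma(B_r)$ tends either (i) to a finite positive limit, or (ii) to $\infty$.

Choose $r_n\to0$ and $k_n\ge k_1$ such that, for some $c_0>0$,
$$\sigma(B_R)\le k_nR^d\quad(r_n\le R\le5R_0),\qquad\sigma(B_{r_n})\ge c_0k_nr_n^d.\tag{10}$$
In case (i), take $k_n$ equal to a large constant $k$. In case (ii), take $k_n=\sup_{1/n\le R\le5R_0}R^{-d}\sigma(B_R)\to\infty$, and let $r_n$ attain at least half of this supremum.

In both cases $\tau_n=\tau(r_n,k_n)\to0$. In case (ii) this holds because $k_nr_n^d\le C$, which gives $\tau_n\le Ck_n^{-1/\alpha}$.

Put $u_n=k_n^{-1}u(r_nx,\tau_nt)$, and define $v_n$ likewise. Traces and defect measures are rescaled by the same change of variables and divided by $k_nr_n^d$. By (10), along a subsequence the rescalings of $\sigma$ converge to a measure $\sigma_\infty\ne0$. Those of $\mu,\nu,\omega$ converge to $f_\mu(0)\sigma_\infty$, $f_\nu(0)\sigma_\infty$ and $f_\omega(0)\sigma_\infty$. By (10) and Lemma 10, the rescalings of the listed defect measures tend to zero on bounded sets.

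Lemma 9 gives, for $R\ge1$, $t<cR^p$ and large $n$,
$$\int_{B_R}u_n(t)\le CR^d,\qquad\sup_{B_R}u_n(t)\le C(t/R^p)^{-\alpha},\qquad\int_0^t\!\!\int_{B_R}|a_{u_n}|\le C_Rt^\delta,\tag{11}$$
and the same bounds for $v_n$.

Along a subsequence the rescaled domains converge to a model domain $D$. By Lemma 6, $u_n$ and $v_n$ converge to solutions $U,V$ on $\overline D\times(0,\infty)$. By (11), the functions and their fluxes converge in $L^1_{\rm loc}$ up to $t=0$. We can therefore pass to the limit in the equations, including their initial data, and in (6). We find that $U$, $V$ and $(U-V)_+$ have traces
$$f_\mu(0)\sigma_\infty,\qquad f_\nu(0)\sigma_\infty,\qquad f_\omega(0)\sigma_\infty .$$
It now suffices to prove the conclusion of the theorem for the pair $U,V$. This is immediate if they are ordered for small times.

*Case (i).* Since $k_n=k$ is fixed, the rescaled measures $\mathscr E_\ell$ also tend to zero. Hence $\nabla h_k(U)=\nabla h_k(V)=0$. By the equation, $U$ and $V$ are constants, so they are ordered.

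*Case (ii), $h(z)=z^m$.* We check the hypotheses of Proposition 13. The first holds because the traces are nonzero. For the second, (11) gives, locally in $x$, $U\le Ct^{-\alpha}$ for small $t$ and $U\le C$ for large $t$. Thus $\lambda U(x,\lambda^\gamma)\le C(\lambda+\lambda^{1-\alpha\gamma})\to0$, and likewise for $V$. For the third, the operation $u\mapsto u_\lambda$ commutes with the rescaling. So the limit defect measures vanish for rational parameters, and by continuity for all parameters. Hence $U$ and $V$ are ordered for small times. This proves the theorem for powers.

*Case (ii), general $h$.* Since $k_n\to\infty$, $U$ and $V$ solve the equation with nonlinearity $z^m$. The power case applies to them. ∎

**Proof of Theorem 2.** Lemma 8 gives local bounds on $u$ and its flux in which $u$ enters only through its mass. On $\mathbb R^d$, apply it also to $R^du(Rx,R^{p+d\gamma}t)$. This gives
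$$\frac1R\int_0^t\!\!\int_{B_{2R}}|a_u|\le C\big(tR^{-p-d\gamma}\big)^\delta\to0\qquad(R\to\infty).$$
So in both settings we may test the equation and (6) with functions of $t$ alone. This gives conservation of mass and $\int(u-v)_+(t)\le\omega(\overline\Omega)$. By Theorem 1, $\omega=(\mu-\nu)_+$. This proves the contraction estimate and uniqueness.

For bounded data on a bounded domain, the implicit Euler scheme gives a bounded solution, as in [AL]. For general $\mu$, approximate narrowly by bounded densities; on $\mathbb R^d$, use expanding balls as domains. Lemmas 6 and 8 give a limit solution. The flux estimate gives, uniformly along the approximation,
$$\Big|\int\phi\,u(t)-\int\phi\,du(0)\Big|\le C_\phi t^\delta\qquad(\phi\in C_c^1(\mathbb R^d),\ t\text{ small}).\tag{12}$$
So the limit has trace $\mu$.

If $\mu_n\to\mu$ narrowly, the same argument and uniqueness identify every limit point of $S_t\mu_n$ with $S_t\mu$. By (5) and conservation of mass, the convergence holds in $L^1$, locally uniformly in $t>0$.

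For bounded $\Omega$, the Wasserstein distance metrizes narrow convergence, and (12) gives joint continuity at $t=0$. The semigroup law follows from uniqueness. ∎

**Proof of Theorem 3.** Here (H) reads $p>2d/(d+1)$. By Theorem 1, $w=u-v$ tends to $0$ in $L^1_{\rm loc}$ as $t\to0$.

For $p>2$, DiBenedetto and Herrero proved that two nonnegative solutions on $\mathbb R^d\times(0,T)$ whose difference tends to $0$ in $L^1_{\rm loc}$ coincide [DH1; Di, Ch. XI]. The case $p=2$ is Widder's classical theorem.

Let $p<2$. Then $b=a_u-a_v$ satisfies $b\cdot\nabla w\ge c|b|^{p'}$. Choose $\beta>0$ with $\vartheta=(1+\beta)(p-1)<1$, and put $N=p/(1-\vartheta)$ and $\eta=R^{-p/(2-p)}$. Define
$$g(z)=\operatorname{sign}(z)\big(1-(1+|z|/\eta)^{-\beta}\big),\qquad G(z)=\int_0^zg .$$
Then $G(z)\le|z|\le C(G(z)+\eta)$. Let $\phi$ be a cutoff between $B_R$ and $B_{2R}$, and let $Y(t)=\int G(w)\phi^N$. Testing with $g(w)\phi^N$ and using Young's inequality gives
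$$Y'\le CR^{-p}\int g'(w)^{1-p}\phi^{N-p}\le C\eta\int\big[(1+|w|/\eta)\phi^N\big]^\vartheta\le C(Y+\eta R^d).$$
Since $Y(0+)=0$, we get $\int_{B_R}|w(t)|\le C_tR^{d-p/(2-p)}$. This tends to $0$ as $R\to\infty$. ∎

## 6. The stationary problem: proof of Theorem 4

In this section $a_u=A(\nabla u)$, and $T_\ell$ denotes truncation at $\pm\ell$. Write $\mu=\mu_0+\mu_s$ and $\mu_s=\mu_s^+-\mu_s^-$. Here $\mu_0$ vanishes on sets of zero $p$-capacity, and $\mu_s$ is carried by such a set.

We use the following properties of a renormalized solution $u$, taken from [DMOP, §2]. We have $T_\ell u\in W^{1,p}_0(\Omega)$ for all $\ell$, and these truncations define $\nabla u$. The quasi-continuous representative of $u$ is finite quasi-everywhere, and $a_u\in L^1(\Omega)$. Finally,
$$\int a_u\cdot\nabla\zeta=\int\zeta\,d\mu_0+\int\zeta^{+\infty}d\mu_s^+-\int\zeta^{-\infty}d\mu_s^-\tag{13}$$
whenever $\zeta\in W_0^{1,p}\cap L^\infty$ agrees, for some $\ell$, with functions $\zeta^{\pm\infty}\in C^1(\mathbb R^d)$ on $\{\pm u>\ell\}$.

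Call $g$ *admissible* if it is piecewise $C^1$ and Lipschitz, with $g'$ compactly supported. Set $u=\pm\infty$ $\mu_s^\pm$-a.e. Then (13) gives
$$\int a_u\cdot\nabla(g(u)\phi)=\int g(u)\phi\,d\mu\tag{14}$$
for $\phi\in C^1_c(\Omega)$, and for all $\phi\in C^1(\mathbb R^d)$ if $g(0)=0$. Taking $g=T_\ell/\ell$ shows that
$$\ell^{-1}|\nabla T_\ell u|^p\,dx\rightharpoonup|\mu_s|\quad\text{against }C(\overline\Omega)\text{ as }\ell\to\infty.\tag{15}$$

Let $u,v$ be two renormalized solutions.

### Step 1: the defect identity

For $\lambda\in[1,2]$ put
$$Q(\xi,\xi')=(A(\xi)-A(\xi'))\cdot(\xi-\xi'),\qquad e_\lambda=1_{\{|u-\lambda v|<1\}}Q(\nabla u,\lambda\nabla v)\ge0,$$
and let $\theta_\lambda=T_1(u-\lambda v)$. Let $\psi_\ell(z)=\min\{1,(2-|z|/\ell)_+\}$ and $\phi\in C^1(\mathbb R^d)$.

Use $\zeta=\theta_\lambda\psi_\ell(u)\psi_\ell(v)\phi$ in (13) for $u$, and subtract $\lambda^{p-1}$ times (13) for $v$. In both identities $\zeta^{\pm\infty}=0$. The terms in which $\psi_\ell$ is differentiated are bounded by
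$$\frac C\ell\int\big(|\nabla T_{2\ell}u|^p+|\nabla T_{2\ell}v|^p\big)|\phi| .$$
Taking $\phi=1$ and letting $\ell\to\infty$ gives $\int e_\lambda\le C|\mu|(\Omega)$.

For general $\phi$, all the other terms now converge by dominated convergence. By (15), the limit of the remaining terms is a linear functional of $\phi$ bounded by $C\int|\phi|\,d|\mu_s|$. So there is a function $o_\lambda$, with $|o_\lambda|\le C$ uniformly in $\lambda$, such that
$$\int\theta_\lambda(a_u-\lambda^{p-1}a_v)\cdot\nabla\phi+\int e_\lambda\phi=(1-\lambda^{p-1})\int\theta_\lambda\phi\,d\mu_0+\int o_\lambda\phi\,d|\mu_s|.\tag{16}$$

Let $\lambda_j=1+1/j$ for $j\ge2$.

**Claim.** *At $|\mu_s|$-a.e. point, $|o_{\lambda_j}|\le\lambda_j^{p-1}-1$ for all $j$ with at most one exception.*

### Step 2: the claim implies the theorem

Take $\phi=1$ in (16). The claim and dominated convergence give $\int e_{\lambda_j}\to0$. By Fatou's lemma $e_1=0$, so $\nabla u=\nabla v$ a.e. on $\{|u-v|<1\}$. Therefore $z_\ell=T_1(T_\ell u-T_\ell v)\in W_0^{1,p}$ satisfies
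$$|\nabla z_\ell|\le|\nabla u|1_{\{\ell-1<|u|<\ell\}}+|\nabla v|1_{\{\ell-1<|v|<\ell\}} .$$
The right side is bounded in $L^p$, by (14) with $g=T_\ell-T_{\ell-1}$. It vanishes outside sets whose measure tends to zero. So $\nabla z_\ell\to0$ in $L^1$, and Poincaré's inequality gives $T_1(u-v)=0$. Thus $u=v$.

### Step 3: choice of scales

Changing the signs of $u,v,\mu$ leaves $o_\lambda$ unchanged. So it suffices to prove the claim $\mu_s^+$-a.e.

Fix $\vartheta\in(d-p,d-1)$. Sets of zero $p$-capacity are $\mathcal H^\vartheta$-null [HKM, Ch. 2]. By the standard density theorems, $\mu_s^+$-a.e. point has the three properties below. Fix one and take it as the origin.

- $\limsup_{r\to0}r^{-\vartheta}|\mu|(B_r)=\infty$.
- It is a $\mu_s^+$-Lebesgue point of every $o_{\lambda_j}$.
- $\nu(B_r)=o(|\mu|(B_r))$ for each measure $\nu$ in the following countable list, all of which are singular with respect to $\mu_s^+$:
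$$|\mu_0|,\quad\mu_s^-,\quad(|\nabla T_\ell u|^p+|\nabla T_\ell v|^p)\,dx\ \ (\ell\in\mathbb N),\quad e_{\lambda_j}dx,\quad\Big(\int_1^2e_\lambda\,d\lambda\Big)dx.\tag{17}$$

Put
$$N(r)=|\mu|(B_r)+\frac1r\int_{B_r\cap\Omega}(|a_u|+|a_v|).$$
Let $r_n\ge1/n$ attain at least half of $\sup_{r\ge1/n}r^{-\vartheta}N(r)$. Then $r_n\to0$, and $N(Rr_n)\le2R^\vartheta N(r_n)$ for $R\ge1$.

Define $k_n$ by $k_n^{p-1}r_n^{d-p}=N(r_n)$, and set $u_n=u(r_n\cdot)/k_n$ and $v_n=v(r_n\cdot)/k_n$. Rescale measures by $\nu_n(E)=\nu(r_nE)/N(r_n)$. Then (14) holds for $u_n$ and $v_n$ with $\mu_n$ in place of $\mu$. For $R\ge1$,
$$|\mu_n|(B_R)+\frac1R\int_{B_R}(|a_{u_n}|+|a_{v_n}|)\le2R^\vartheta,\tag{18}$$
and the left side equals $1$ when $R=1$.

The rescalings of the measures (17) tend to zero locally. In particular $\mu_n^-\to0$, and along a subsequence $\mu_n\rightharpoonup\mu_\infty\ge0$.

### Step 4: compactness

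Let $c_n,c_n'$ be medians of $u_n,v_n$ on $B_1$, and put $w_n=u_n-c_n$. By (14) and (18), $\int_{B_R}|\nabla T_\ell w_n|^p\le C_R\ell$. Let $\chi=d/(d-1)$. The Sobolev–Poincaré inequality gives, in $B_R$,
$$|\{|w_n|\ge\ell\}|\le C_R\ell^{-\chi(p-1)},\qquad|\{|\nabla w_n|>s\}|\le C_R\big(\ell^{-\chi(p-1)}+\ell s^{-p}\big).$$
Optimizing in $\ell$, we see that $|w_n|^{p-1}$ and $a_{u_n}$ are bounded in $L^q_{\rm loc}$ for some $q>1$. By Rellich's theorem for the truncations, a subsequence of $w_n$ converges a.e. to a finite function $U$.

Letting $g$ increase to $1_{(c,\infty)}$ in (14) gives $\operatorname{div}(1_{\{w_n>c\}}a_{u_n})+|\mu_n|\ge0$. These nonnegative distributions have locally bounded mass by (18). Hence $\Delta_pT_\ell w_n$ is locally bounded in the space of measures.

A weakly convergent sequence in $W^{1,p}$ with this property has gradients that converge in measure [BM]. So we may assume $\nabla u_n\to\nabla U$ a.e. and $a_{u_n}\to a_U$ in $L^1_{\rm loc}$. In the same way $v_n-c_n'\to V$. Thus
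$$-\operatorname{div}a_U=-\operatorname{div}a_V=\mu_\infty\quad\text{in }\mathbb R^d.\tag{19}$$
Let $g\le0$ be admissible and nondecreasing, and let $\phi\ge0$. Since $\mu_n^-\to0$, (14) and Fatou's lemma give
$$\int g'(U)|\nabla U|^p\phi\le\int|g(U)|\,|\nabla U|^{p-1}|\nabla\phi|.\tag{20}$$

This implies $(U-c)_-\in W^{1,p}_{\rm loc}$ for every constant $c$. To see it, let $W=1+(U-c)_-$. Suppose that $W^\beta|\nabla W|^{p-1}$ and $W^{\beta+p-1}$ are locally integrable, as they are for small $\beta>0$. Take $g(U)=1-\min(W,\ell)^\beta$ in (20) and let $\ell\to\infty$. This gives $W^{\beta-1}|\nabla W|^p\in L^1_{\rm loc}$. By Sobolev's inequality, $W^{\chi(\beta+p-1)}\in L^1_{\rm loc}$. By Hölder's inequality, the supposition then holds with $\beta$ replaced by $\beta+(\chi-1)(\beta+p-1)/p$. After finitely many steps $\beta\ge1$, as required.

Next we show that $\mu_\infty\ne0$. Otherwise $|\mu_n|\to0$ locally, and (20) also holds for $-U$. So $U\in W^{1,p}_{\rm loc}$, and $U$ is $p$-harmonic. The interior gradient estimate and (18) give
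$$\sup_{B_{R/2}}|\nabla U|^{p-1}\le CR^{-d}\int_{B_R}|a_U|\le CR^{\vartheta+1-d}\to0 .$$
Thus $a_U=0$, and likewise $a_V=0$. This contradicts the normalization at $R=1$ in (18).

By (19), neither $\nabla U$ nor $\nabla V$ vanishes identically.

### Step 5: rigidity

We show that, along a subsequence, for all but at most one $\lambda\in(1,2)$,
$$\theta_\lambda(r_nx)=T_1\big(k_n(u_n-\lambda v_n)\big)\ \text{ converges a.e. to a constant }\bar\theta_\lambda\in[-1,1].\tag{21}$$
It suffices to consider the values $\lambda_j$. After passing to a subsequence, one of three cases occurs.

*(a) $k_n\to0$.* The difference between the function in (21) and the constant $T_1(k_n(c_n-\lambda c_n'))$ tends to $0$ a.e. A diagonal subsequence gives (21).

*(b) $\inf k_n>0$ and $|c_n|+|c_n'|\to\infty$.* We may assume that the direction of $(c_n,c_n')$ converges. For all but at most one $\lambda$, the sequence $c_n-\lambda c_n'$ then tends to $+\infty$ or to $-\infty$. So (21) holds with $\bar\theta_\lambda=\pm1$.

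*(c) $\inf k_n>0$ and $c_n,c_n'$ converge.* Adding constants to $U$ and $V$, we may assume $u_n\to U$ and $v_n\to V$. The rescaling of $|\nabla T_\ell u|^pdx$ is $k_n1_{\{|u_n|<\ell/k_n\}}|\nabla u_n|^pdx$, and it tends to zero for each $\ell$. Since $\nabla U\not\equiv0$, this forces $k_n\to\infty$.

Take $g(z)=T_1(z_-)$ in (14). Since $g(+\infty)=0$,
$$\Big|\int T_1(u_-)\,a_u\cdot\nabla\phi\Big|\le\int|\phi|\,d(|\mu_0|+\mu_s^-)+\int|\phi|\,|\nabla T_1u|^p .$$
Rescaling and passing to the limit gives $\operatorname{div}(1_{\{U<0\}}a_U)=0$. So $U_-\in W^{1,p}_{\rm loc}$ is a nonnegative $p$-harmonic function on $\mathbb R^d$. By Liouville's theorem it is constant. Since $U$ is not constant, $U\ge0$.

Now use (20) with $\phi^p$ in place of $\phi$ and $g(z)=(\ell+\eta)^{1-p}-(\min(z_+,\ell)+\eta)^{1-p}$. It gives
$$\int_{\{U<\ell\}}|\nabla\log(U+\eta)|^p\phi^p\le C\int|\nabla\phi|^p ,$$
uniformly in $\ell$ and $\eta$. Since $U>0$ on a set of positive measure, Poincaré's inequality shows that $U>0$ a.e. and $\log U\in W^{1,p}_{\rm loc}$. The same holds for $V$.

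The last measure in (17) rescales to the density
$$k_n\int_1^21_{\{|u_n-\lambda v_n|<1/k_n\}}\,Q(\nabla u_n,\lambda\nabla v_n)\,d\lambda .$$
Put $\Lambda=U/V$. The condition $|u_n-\lambda v_n|<1/k_n$ defines an interval of length $2/(k_nv_n)$ centred at $u_n/v_n$. So at a.e. point where $1<\Lambda<2$, the density converges to $2V^{-1}Q(\nabla U,\Lambda\nabla V)$.

By Fatou's lemma this limit vanishes. Hence $\nabla\log\Lambda=0$ a.e. on $\{1<\Lambda<2\}$. The truncation of $\log\Lambda$ to $[0,\log2]$ is therefore a constant, say $\log\lambda_*$. For every $\lambda\in(1,2)\setminus\{\lambda_*\}$, the function $U-\lambda V$ has one strict sign a.e. So (21) holds with $\bar\theta_\lambda=\pm1$.

### Step 6: proof of the claim

Let $\lambda=\lambda_j$ be non-exceptional. Use $\phi(x/r_n)$ in (16), with $\phi\in C_c^1(\mathbb R^d)$, and divide by $N(r_n)$. The terms containing $e_\lambda$ and $\mu_0$ vanish in the limit. By (19) and (21), what remains is
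$$\bar\theta_\lambda(1-\lambda^{p-1})\int\phi\,d\mu_\infty=o_\lambda(0)\int\phi\,d\mu_\infty .$$
Since $\mu_\infty\ne0$ and $|\bar\theta_\lambda|\le1$, we get $|o_\lambda(0)|\le\lambda^{p-1}-1$. This proves the claim and Theorem 4. ∎
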